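\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbf R}
\newcommand{\D}{\mathcal D}
\newcommand{\step}[1]{\medskip\noindent\underline{\it Step #1.}\quad}

\title{\bf Non-uniqueness of the zero dissipation limit with vacuum\\ for 1-D compressible Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We show that physical viscosity does not select a unique solution of one-dimensional isentropic gas dynamics. For every $\gamma>1$ we construct H\"older continuous initial data of arbitrarily small total variation, which are smooth and have positive density except at one point. When these data are regularized in a shrinking neighborhood of that point, the Navier--Stokes solutions converge, along two sequences of viscosities, to two different entropy solutions of the Euler equations. The proof uses a self-similar chain of collapsing clouds of gas and a sharp lower bound, uniform in the viscosity, for the energy dissipated by a front entering a cold gas.
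\end{abstract}

\noindent\textbf{Keywords}: compressible Navier--Stokes equations, zero dissipation limit, vacuum, non-uniqueness.

\section{Introduction and main result}

This paper concerns the limit $\e\to0$ in the isentropic Navier--Stokes system
\begin{equation}\label{ns}
\rho_t+(\rho u)_x=0,\qquad (\rho u)_t+(\rho u^2+p(\rho))_x=\e u_{xx},\qquad x\in\R,\ t>0.
\end{equation}
Here $\rho$ is the density, $u$ is the velocity, the viscosity $\e>0$ is constant, and $p(\rho)=\rho^\gamma/\gamma$ with $\gamma>1$. The formal limit is the Euler system
\begin{equation}\label{eul}
\rho_t+(\rho u)_x=0,\qqu\ (\rho u)_t+(\rho u^2+p(\rho))_x=0,
\end{equation}
which is strictly hyperbolic for $\rho>0$ and degenerates at vacuum. Weak solutions of \eqref{eul} need a selection principle, and the limit $\e\to0$ is the natural candidate.

One line of work identifies the limit for particular wave patterns. Hoff--Liu \cite{HL} treated a shock, Xin \cite{X93} a rarefaction wave, and Li--Wang--Wang \cite{LWW} two interacting shocks. Huang--Li--Wang \cite{HLW}, the starting point of this paper, treated a rarefaction wave connected to vacuum. They cut the wave off at a small density depending on $\e$ and obtained a rate of convergence. A second line gives compactness for general data. Following DiPerna \cite{Di83} and Lions--Perthame--Souganidis \cite{LPS} for artificial viscosity, Chen--Perepelitsa \cite{CP} proved that solutions of \eqref{ns} converge to an entropy solution of \eqref{eul} \emph{along a subsequence}. Their limiting data may contain vacuum.

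This leaves the basic question: \emph{is the limit determined by the initial data?} For strictly hyperbolic systems with artificial viscosity and small $BV$ data it is, by Bianchini--Bressan \cite{BB}. For physical viscosity, uniqueness in the class of inviscid limits is recorded as a conjecture by Kang--Vasseur \cite{KV}, who proved it for a weak shock and density-dependent viscosity. Their result was extended to a composite wave in \cite{HWWW}, and by Chen--Kang--Vasseur \cite{CKV} to small $BV$ solutions near a non-vacuum state. In the other direction, Krupa \cite{Kr} used convex integration to obtain non-unique entropy solutions for a suitably chosen pressure law. That method does not produce limits of viscous flows.

We prove that the answer is negative, for every $\gamma>1$, once the initial density may vanish at a single point.

\begin{theorem}\label{main}
Let $\gamma>1$. There are initial data $(\rho_0,u_0)$ and smooth initial data $(\rho_0^\e,u_0^\e)$, defined for small $\e$ and with $\inf\rho_0^\e>0$, that have the following properties.
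\begin{itemize}
\item[(1)] The pair $(\rho_0,u_0)$ is H\"older continuous, has bounded variation, and is constant near $\pm\infty$. On $\R\setminus\{0\}$ it is $C^\infty$ and $\rho_0>0$.
\item[(2)] For some $b>0$ and $C>0$, the difference $(\rho_0^\e-\rho_0,u_0^\e-u_0)$ is supported in $|x|\le C\e^b$, and its norm in $L^\infty\cap W^{1,1}$ is at most $C\e^b$.
\item[(3)] Let $(\rho^\e,u^\e)$ be the global smooth solution of \eqref{ns} with data $(\rho^\e_0,u^\e_0)$. There are two sequences $\e\to0$ along which $(\rho^\e,\rho^\e u^\e)$ converges a.e.\ to finite-energy entropy solutions of \eqref{eul}, in the sense of \cite{CP}, with the same data $(\rho_0,\rho_0u_0)$. For every $T>0$, the two limiting densities differ on a subset of $(0,T)\times\R$ of positive measure.
\end{itemize}
In particular, $\rho^\e$ has no limit as $\e\to0$, even in the sense of distributions.
\end{theorem}

The construction uses a cloud of cold gas whose particles are all aimed at one point of space-time. Left alone, the cloud collapses, rebounds without loss of energy, and flies apart. If one edge first receives a small inward kick, a dense sheet forms and sweeps up the cloud before it collapses. Almost all of the kinetic energy is then dissipated, and there is no rebound. We place such clouds at a geometric sequence of scales, so that the rebound of each kicks the next larger one. Thus a cloud rebounds exactly when its smaller neighbor does not, and the flow at unit scale depends on the parity of the level at which the chain is cut off.

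The difficulty is to prove this for viscous solutions, for which we have no uniform $BV$ or $L^\infty$ bound. A cloud is so sensitive that the stray debris of a neighbor which fails to rebound must be stopped completely, not just made small. We must also exclude any rebound of a kicked cloud without knowing the structure of the swept gas. Lemma \ref{front} handles both points. It shows that a front entering cold gas at relative speed $w$ dissipates at least $w^2/2$ per unit mass, whatever happens behind it.

Several ingredients are borrowed. The time integral of the stress goes back to Kazhikhov--Shelukhin \cite{KS}, and relative energy to Dafermos \cite{Da} and DiPerna \cite{Di79}. Affine flows and the virial functional are classical; see \cite{Si} and \cite{X98}. The sheet follows the dynamics of sticky particles \cite{BG}. An infinite chain in which each collision prevents the next was used by Bressan--Nguyen \cite{BN} for sticky particles in several dimensions.

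\begin{remark}\rm
The scaling $(x,\rho,u,\e)\mapsto(rx,r^{2/(\gamma-1)}\rho,ru,r^{2\gamma/(\gamma-1)}\e)$ makes the supremum and the total variation of $(\rho_0,u_0)$ as small as we wish. So smallness in $BV$ does not give uniqueness of inviscid limits near vacuum.
\end{remark}

\begin{remark}\rm
As in \cite{HLW,CP,KV}, the viscous data depend on $\e$. They are modified only on an interval whose length is comparable to the local viscous length $\e/(\rho|u|)$. We do not decide whether convergence can also fail for data independent of $\e$. Nor do we claim that the two limits are bounded.
\end{remark}

Section 2 constructs the data and proves three lemmas on affine waves. Section 3 proves Theorem \ref{main}. Unless stated otherwise, $C,c,c_0,c_1$ denote positive constants depending only on $\gamma$.

\section{Affine waves}

Multiplying $\rho$ and $\e$ by the same constant, we may take $p=\kappa\rho^\gamma/\gamma$ with $\kappa>0$ as small as we like. In terms of the mass label $m$, system \eqref{ns} reads
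\begin{equation}\label{lag}
x_t=u,\qquad x_m=v=1/\rho,\qquad u_t+P_m=0,\qquad P=p-\e u_m/v=p-\e(\log v)_t .
\end{equation}
The internal energy is $e=pv/(\gamma-1)$. The \emph{dissipation} is the measure
$$d\D=\e\,\frac{u_m^2}{v}\,dm\,dt=\e u_x^2\,dx\,dt.$$

Put $\alpha=\gamma/(\gamma-1)$, $\varrho(\xi)=(1-\xi^2)^{\alpha-1}$ and $M_*=\int_{-1}^1\varrho$. An \emph{affine wave} with mass factor $\omega>0$ is the flow
\begin{equation}\label{wave}
\bar x=x_c+u_ct+a(t)\xi,\qquad dm=\omega\varrho(\xi)\,d\xi,\qquad |\xi|<1,\qquad a''=\frac{2\kappa\omega^{\gamma-1}}{\gamma-1}a^{-\gamma}.
\end{equation}
Bars will always refer to such a wave. Its specific volume is $\bar v=a/(\omega\varrho)$. Since $\bar u_x=a'/a$ is independent of $x$, the wave solves \eqref{lag} in its interior for every $\e$. The first integral of the equation for $a$ shows that, as $\kappa\to0$,
\begin{equation}\label{lim}
a(t)\to|a(0)+a'(0)t|\quad\text{locally uniformly}.
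\end{equation}
The derivatives converge wherever the limit is positive.

We now define the data. Let $\lambda>0$ be small, let $V$ be large, and put $x_*=5\lambda/(2-\lambda)$, so that $x_*=\frac\lambda2(x_*+5)$. The \emph{rest frame} is given by
$$\hat x=x-x_*-1+\tfrac32t,\qquad \hat u=u+\tfrac32.$$
Let $\varphi_0(\xi)$ equal $0$ for $\xi\le\frac12$, equal $1$ for $\xi\ge\frac34$, and be linear in between. Define $\beta>0$ by
\begin{equation}\label{beta}
\beta M_*=\int_{-1}^1\varphi_0(\xi)\,(\xi-\tfrac12)\,\varrho(\xi)\,d\xi.
\end{equation}
\emph{Stage $0$} consists of three affine waves:
\begin{center}
\begin{tabular}{llll}
 & initial interval & initial velocity & mass factor\\[2pt]
shell $S_0$ & $-0.9\lambda\le x\le-0.7\lambda$ & $u=Vx/\lambda$ & $\lambda$\\
cloud $C_0$ & $-1\le\hat x\le1$ & $\hat u=-\hat x$ & $1$\\
buffer $B_0$ & $2\le\hat x\le3$ & $\hat u=\hat x/12$ & $\beta$
\end{tabular}
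\end{center}
\emph{Stage $k$}, with waves $S_k,C_k,B_k$, is the image of stage $0$ under $k$ applications of the following symmetry of \eqref{ns}:
\begin{equation}\label{scale}
(t,x,\rho,u,\e)\mapsto\big(\lambda t,\ \tfrac\lambda2x,\ 2^{-2/(\gamma-1)}\rho,\ \tfrac12u,\ \Lambda\e\big),\qquad\Lambda=4^{-\alpha}\lambda .
\end{equation}
To work \emph{in the units of stage $k$} means to undo these scalings. We also add a shell $S_*$, the mirror image of $S_0$, centered at $x=7$ and moving to the right. From left to right the waves are
$$S_0,\ S_1,\ S_2,\ \dots\ \ (x=0)\ \ \dots,\ C_2,\ B_2,\ C_1,\ B_1,\ C_0,\ B_0,\ S_*.$$

Let $\sigma>0$ be small. Choose $(\rho_0,u_0)$ smooth on $\R\setminus\{0\}$, invariant under \eqref{scale} on $[-\lambda,x_*+5]$, equal to $(\sigma,-V)$ for $x\le-1$, and equal to $(\sigma,V)$ for $x\ge8$. We require that $u_0$ be independent of $\kappa,\sigma$ and equal the prescribed velocity on each wave. We require that $\rho_0$ equal the density of a wave wherever that density exceeds $\sigma$, and that $0<\rho_0\le\sigma$ elsewhere. On $(\lambda/2)^k([-\lambda,-\lambda^2/2]\cup[x_*,x_*+5])$ this condition is read in the units of stage $k$. The gas outside the waves is called \emph{ambient}. By self-similarity, $(\rho_0,u_0)$ satisfies part (1) of Theorem \ref{main}, with value $(0,0)$ at $x=0$.

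Next fix a smooth pair that agrees with $(\rho_0,u_0)$ outside $I=(-\lambda/2,x_*)$ and has density in $(0,\sigma]$ on $I$. Its velocity is taken independent of $\kappa,\sigma$. The \emph{$n$-th data} are obtained by replacing $(\rho_0,u_0)$ on $(\lambda/2)^nI$ with the $n$ times rescaled copy of this pair. This removes all stages beyond $n$. We consider the solution with the $n$-th data and viscosity $\e\le\e_0\Lambda^n$. In the units of every stage $k\le n$, the viscosity is then at most $\e_0$.

The parameters are chosen in the order $\lambda$, $V$, $\kappa$, and then $\sigma,\e_0$. The symbol $o(1)$ refers to the limit $\kappa\to0$ with $\lambda,V$ fixed, where $\sigma(\kappa),\e_0(\kappa)\le\kappa^2$ are as small as Lemma \ref{stab} requires. It is uniform in $n,k,\e$. Accordingly, we may argue along an arbitrary sequence $\kappa\to0$, with $n,k,\e$ varying, and pass to subsequences.

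Put $\tau=21/20$. In the limit \eqref{lim}, the cloud $C_0$ occupies $|\hat x|\le|1-t|$, and the right end of $B_1$ is at $\hat x=-1-\frac\lambda2+\frac78t$. On $B_0$ we have $\hat x=(t+12)\hat u$ with $\frac16\le\hat u\le\frac14$. Hence
\begin{equation}\label{disj}
S_0,\ B_1,\ C_0,\ B_0,\ S_*\ \text{ stay a positive distance apart for }0\le t\le\tau .
\end{equation}
In the units and rest frame of stage $1$, the left end of $C_0$ moves with velocity $\frac12$ until the collapse.

For the rest of this section we use the units of one stage. A label $m$ in a wave is called a \emph{wall up to time $T'$} if
$$\int_0^{T'}|u-\bar u|^2(t,m)\,dt\le\e^{1/3},\qquad\int_0^{T'}P^2(t,m)\,dt\le\kappa .$$
The next lemma produces walls. It assumes nothing about the solution outside the wave.

\begin{lemma}\label{front}
Fix a wave and a time $T$ such that $a(0)+a'(0)t>0$ on $[0,T]$. Suppose that the dissipation on the labels of the wave, up to a time $T'\le T$, is bounded independently of $\kappa$. Then there are a nondecreasing front $\mu_-(t)$ and a nonincreasing front $\mu_+(t)$, which start within $o(1)$ of the two end labels and have jumps of size $o(1)$. They are stopped at time $T'$, or earlier if they come within a distance $o(1)$ of each other. They have the following properties.
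\begin{itemize}
\item[(i)] Let $t$ be at most the stopping time. On $[\mu_-(t),\mu_+(t)]$ we have $x(t)-\bar x(t)\to0$ in $L^2$ and $u(t)-\bar u(t)\to0$ in distributions. Every subinterval of fixed length contains a wall up to time $t$.
\item[(ii)] Along a subsequence, $\mu_\pm$ converge uniformly to absolutely continuous functions. The dissipation in any fixed neighborhood of a front, within the wave, has a limit as a measure in $t$ that is at least
\begin{equation}\label{sharp}
\tfrac12\,\bar v(t,\mu_\pm)^2\,|\mu_\pm'|^3\,dt .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Fix $\vartheta\in(0,\frac18)$ and restrict to the labels with $|\xi|\le1-\vartheta$. There the data agree exactly with the wave. In this proof $C$ may depend on $\vartheta,\lambda,V,T$ and on the dissipation bound. At the end we let $\vartheta\to0$ sufficiently slowly with $\kappa$. Set
$$d=u-\bar u,\qquad y=\frac1\e\int_0^t(P-\bar P)\,dt',\qquad q=\log\frac{\bar v}v,\qquad N=1-\exp(-y).$$
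From \eqref{lag} we get
\begin{equation}\label{y}
\e y_m=-d,\qquad q=y-\frac1\e\int_0^t(p-\bar p)\,dt',\qquad y_t=\frac\e v\,y_{mm}+f,
\end{equation}
where $f=(p-\bar p)/\e-(a'/a)(\exp q-1)$.

\step{1} \emph{Construction of the fronts.} Let $\mu_-$ start at $\xi=-1+\vartheta$ and move to the right at speed $\kappa^{1/4}$. Whenever $|N(t,\mu_-)|$ reaches $1-\vartheta$, let $\mu_-$ jump to the nearest label on its right where $|N|=1-2\vartheta$. Define $\mu_+$ symmetrically, and stop when $\mu_+-\mu_-\le\vartheta$. By uniform continuity of $N$ there are only finitely many jumps. At the fronts, $|y|\le K:=\log(1/\vartheta)$. Put
$$\nu=\kappa^{1/3},\qquad\Gamma=\exp\big(-\nu(m-\mu_-)/\e\big)+\exp\big(-\nu(\mu_+-m)/\e\big).$$
We claim that between the fronts
\begin{equation}\label{bar}
|y|<2K\Gamma,\qquad|q-y|\le C\kappa^{5/12}\Gamma,\qquad|f|\le C\kappa\Gamma/\e .
\end{equation}
A label between the fronts at time $t$ was between them at all earlier times. At such a label $\Gamma_t\ge\kappa^{7/12}\Gamma/\e$, and jumps only increase $\Gamma$. Thus $\int_0^t\Gamma\,dt'\le\e\kappa^{-7/12}\Gamma$. While $|q|\le3K\Gamma$ we have $|p-\bar p|\le C\kappa\Gamma$. By \eqref{y} and continuity in time, the last two bounds in \eqref{bar} therefore hold as long as $|y|\le2K\Gamma$. In particular $C^{-1}\le v\le C$ during that time.

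A first point where $|y|=2K\Gamma$ must lie strictly between the fronts. At such a point the last equation in \eqref{y} gives $\kappa^{7/12}\le C(\kappa^{2/3}+\kappa)$, which is false for small $\kappa$. This proves \eqref{bar}. It also shows that every jump is well defined and has size at most $C\e/\nu$.

\step{2} \emph{Proof of (i).} Integrate over the region between the fronts. The dissipation bound gives $\iint d_m^2\le C/\e$. Since $y$ is bounded and $d=-\e y_m$, the inequality $\|y_m\|_2^2\le C(\|y\|_2\|y_{mm}\|_2+\|y\|_2^2)$ yields
\begin{equation}\label{small}
\iint d^2\le C\sqrt\e,\qquad\text{and also}\qquad\iint P^2\le C(\kappa^2+\e).
\end{equation}
Chebyshev's inequality now gives the walls. The other statements follow from $(x-\bar x)_t=d=-\e y_m$.

\step{3} \emph{Proof of (ii).} Consider $\mu=\mu_-$ on a time interval $[t_1,t_2]$. Take a wall $m_*$ up to time $t_2$ in $(\mu(t_2),\mu(t_2)+\vartheta/2)$. Double integrals below are over $t_1<t<t_2$, $\mu(t)<m<m_*$. Single integrals in $t$ are evaluated at $m=\mu(t)$.

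By \eqref{y} and \eqref{bar},
$$N_t=-d_m/\bar v+R,\qquad|R|\le C\kappa^{5/12}\Gamma|d_m|+C\kappa\Gamma/\e .$$
Since $\int\Gamma\,dm\le2\e/\nu$, we have $\iint|R|\le C\kappa^{1/4}$. Let $F(N)=|N|+N^2/2$. Multiply the equation for $N$ by $F'(N)$ and integrate by parts, first smoothing the convex function $|N|$. We use three facts:
\begin{itemize}
\item $F''\ge1$ and $N_m=-\exp(-y)\,d/\e$;
\item $|F'(N)|\le2$ at the front;
\item $F(N)\ge\frac32-4\vartheta$ on every label over which the front jumps.
\end{itemize}
The jumps add up to $\Delta\mu-o(1)$, where $\Delta\mu=\mu(t_2)-\mu(t_1)$. Also $\int F(N)\,dm\le C\e/\nu$ at time $t_1$. The terms at $m_*$ are $o(1)$ because $m_*$ is a wall, and those containing $(1/\bar v)_m$ are $o(1)$ by \eqref{small}. We obtain
\begin{equation}\label{cal1}
\big(\tfrac32-4\vartheta\big)\Delta\mu+\iint\frac{\exp(-y)\,d^2}{\e\bar v}\le2\int\frac{|d|}{\bar v}\,dt+o(1).
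\end{equation}
For a fixed number $w>0$, completing a square gives
$$\frac{\e d_m^2}v\ge-\frac w{\bar v}(d^2)_m-\frac{w^2vd^2}{\e\bar v^2}.$$
By \eqref{bar}, $v/\bar v\le(1+\vartheta)\exp(-y)$ for small $\kappa$. Integrating and using \eqref{cal1}, we find
\begin{align*}
\iint\frac{\e d_m^2}v&\ge\big(\tfrac32-4\vartheta\big)w^2\Delta\mu+\int\frac{wd^2-2(1+\vartheta)w^2|d|}{\bar v}\,dt-o(1)\\
&\ge\big(\tfrac32-4\vartheta\big)w^2\Delta\mu-(1+\vartheta)^2w^3\int\frac{dt}{\bar v}-o(1).
\end{align*}
The left side differs from the dissipation by $O(\sqrt\e)$. Now pass to the limit, using Helly's theorem for $\mu$. Note that $1/\bar v$ is bounded and continuous up to the ends of the wave. The limiting dissipation is at least $\frac32w^2\,d\mu-w^3\,dt/\bar v$ for every $w>0$. Letting $w\to\infty$ shows that $d\mu$ has no singular part, so the convergence of $\mu$ is uniform. Taking rational $w$ close to $\bar v\mu'$ gives \eqref{sharp}. The front $\mu_+$ is treated symmetrically.
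\end{proof}

Between two walls, waves that do not meet are stable, even through a collapse.

\begin{lemma}\label{stab}
Let $m_1<m_2$ be walls up to time $T'\le\tau$. Suppose that the data between them consist of ambient gas and of waves, or parts of waves, from the list \eqref{disj}. Then the dissipation between the walls up to $T'$ is $o(1)$. Uniformly for $t\le T'$, the differences $x-\bar x$ and $u-\bar u$ are $o(1)$ in $L^2(dm)$ on these waves, and the ambient kinetic energy is $o(1)$. The internal energy is $o(1)$ if $t$ stays away from $1$.
\end{lemma}

\begin{proof}
Near each wave set
$$U=u_c+a'\xi,\qquad G=\frac{\kappa\omega^{\gamma-1}a^{1-\gamma}}{\gamma-1}(1-\xi^2),\qquad\xi=\frac{x-x_c-u_ct}{a},$$
allowing $|\xi|$ to be slightly larger than $1$. Extend $U$ and $G$ smoothly, with $G$ negative and bounded away from zero outside these neighborhoods. In the neighborhoods the residuals
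$$r_1=U_t+UU_x+G_x,\qquad r_2=G_t+UG_x+(\gamma-1)GU_x$$
vanish. Extend $\bar p$ by zero and put
$$H_0=\frac p{\gamma-1}-\rho G+\bar p,\qquad H=\tfrac12\rho(u-U)^2+H_0.$$
Then $H_0\ge0$ by convexity, and \eqref{ns} gives
\begin{align*}
&H_t+\big(uH+(P-\bar p)(u-U)\big)_x+\e u_x(u_x-U_x)\\
&\qquad=-U_x\big(\rho(u-U)^2+(\gamma-1)H_0\big)-\rho\big((u-U)r_1+r_2\big).
\end{align*}
Where $r_1$ or $r_2$ is nonzero, $\rho\le C_\kappa H_0$. So the right side is at most $C_\kappa H$; here $C_\kappa$ also depends on $\lambda,V$. The flux through the walls is at most $C_\kappa\e^{1/6}$, and initially $\int H\,dx\le C_\kappa\sigma$. Gronwall's inequality gives
$$\sup_t\int H\,dx+\iint\e u_x^2\,dx\,dt\le C_\kappa(\sigma+\e_0^{1/6}).$$
A second application, to $(x-\bar x)_t=(u-U(t,x))+(U(t,x)-U(t,\bar x))$, controls $x-\bar x$ and then $u-\bar u$. Finally $p\le C(H_0+\bar p)$, and $\int\bar p\,dx=o(1)$ away from $t=1$. It remains to choose $\sigma$ and $\e_0$ small in terms of $\kappa$.
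\end{proof}

When waves do meet, we use the following monotonicity formulas.

\begin{lemma}\label{vir}
Let $m_1<m_2$ be walls up to a bounded time $T'$, with bounded mass and initial energy between them. Then the energy and the dissipation between them are bounded up to $T'$. Moreover, with integrals over $(m_1,m_2)$ and $t_1<t_2\le T'$, the following hold.
\begin{itemize}
\item[(i)] If $\varphi(m)$ is Lipschitz and nondecreasing, then $\int\varphi u(t_2)\,dm\ge\int\varphi u(t_1)\,dm-o(1)$.
\item[(ii)] Let $\theta=t-t_0$, and let $\zeta(m)$ be Lipschitz with $\theta\zeta'\le0$ on $[t_1,t_2]$. Then
$$Q(t)=\int\Big(\tfrac12(x-\theta u-\zeta)^2+\theta^2e\Big)dm\quad\text{satisfies}\quad Q(t_2)+\int_{t_1}^{t_2}\!\!\int\theta^2\,d\D\le Q(t_1)+o(1).$$
\end{itemize}
Both statements hold in any fixed Galilean frame.
\end{lemma}

\begin{proof}
The work done at the walls is $o(1)$, which gives the energy bound. Since $\int v\,dm$ and $\int e\,dm$ are bounded, $\e\int|\log v|\,dm=o(1)$ uniformly in $t$. Thus (i) follows from
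$$\frac d{dt}\int\varphi u=\int\varphi'\big(p-\e(\log v)_t\big)-[\varphi P]_{m_1}^{m_2}.$$
Next, $\int_0^tP(t',m)\,dt'=\int_0^tP(t',m_2)\,dt'+\int_m^{m_2}(u(t)-u(0))$ is bounded. Hence $\iint p\,dm\,dt$ is bounded. Since $e=C\kappa^{1/\gamma}p^{1-1/\gamma}$, we get $\iint e\,dm\,dt=o(1)$. A direct computation gives
$$Q'+\theta^2\!\int\frac{\e u_m^2}v=(3-\gamma)\theta\!\int e+\theta\!\int\zeta'\big(p-\e(\log v)_t\big)+\theta\big[\e u+P(x-\theta u-\zeta)\big]_{m_1}^{m_2}.$$
The term $\theta\int\zeta'p$ is nonpositive. All other terms on the right have time integral $o(1)$.
\end{proof}

\section{Proof of Theorem \ref{main}}

Consider the solution with the $n$-th data and $\e\le\e_0\Lambda^n$. Call stage $k$ \emph{elastic} if $n-k$ is even, and \emph{inelastic} if $n-k$ is odd. Define $d_*>0$ by $3d_*=\int_{1/4<|\xi|<1}\varrho$. The main theorem will follow from this statement.

\begin{theorem}\label{parity}
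The parameters can be chosen so that the following holds for all $0\le k<n$ and $0<\e\le\e_0\Lambda^n$. In the units and rest frame of stage $k$, for $1.04\le t\le1.05$,
$$\int_{|\hat x|\le1/100}\rho\,d\hat x\ \ \begin{cases}\le M_*-2d_*&\text{if stage $k$ is elastic},\\ \ge M_*-d_*&\text{if stage $k$ is inelastic}.\end{cases}$$
\end{theorem}

We follow stage $k$ up to the time $\tau_k$, where
$$\tau_0=\tau,\qquad\tau_k=\begin{cases}\tau\lambda^k&\text{if $k\ge1$ is elastic},\\ \tau\lambda^{k-1}&\text{if $k\ge1$ is inelastic}.\end{cases}$$
Thus $\tau_{k+1}\le\tau\lambda^k\le\tau_k$, with equalities if $k<n$ is elastic.

Let $\delta_0>0$ be a small constant depending only on $\gamma$. For some $t_*\le\tau$, put $T_k=\min(t_*,\tau_k)/\lambda^k\le\tau/\lambda$. We make the \emph{a priori assumptions} that, in the units of each stage $k\le n$,
\begin{equation}\label{ass}
\int_0^{T_k}\!\!\int_{B_k}(t+12)^2\,d\D\le\delta_0,\qquad\int_0^{T_k}\!\!\int_{S_k}d\D\le\lambda^{-2}.
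\end{equation}
The second bound is also assumed for $S_*$, up to time $T_0$.

Under these assumptions, each of these waves contains a wall up to time $T_k$. Indeed, by Lemma \ref{front}(ii) and H\"older's inequality, for any continuous weight $\chi(t)>0$ a limiting front crosses a mass of at most
$$\Big(2\lim\iint\chi\,d\D\Big)^{1/3}\Big(\int_0^{\tau/\lambda}\frac{dt}{\sqrt\chi\,\min\bar v}\Big)^{2/3}.$$
For a buffer, $\bar v\ge c(t+12)$ and $\chi=(t+12)^2$, so this is at most $C\delta_0^{1/3}$, independently of $\lambda$. For a shell, $\bar v\ge c(1+Vt/\lambda)$ and $\chi=1$, so it tends to zero as $V\to\infty$. We choose $\delta_0$ small, and $V$ large in terms of $\lambda$, so that no front enters $|\xi|\le\frac12$. Lemma \ref{front}(i) then gives the walls.

\begin{lemma}[A priori estimates]\label{apr}
If $\lambda$ is small, $V$ is chosen as above and $\kappa$ is small, then \eqref{ass} implies the same bounds with the right sides halved. If $t_*=\tau$, the conclusion of Theorem \ref{parity} holds.
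\end{lemma}

\begin{proof}
\step{1} \emph{The shells and the elastic stages.} Work in the units and rest frame of stage $k$, between the walls in $S_k$ and $B_k$. The gas to the left of $C_k$ has mass at most $C\lambda$, and initially lies within distance $C\lambda$ of $C_k$. Apart from the shells and the ambient gas, its velocity is bounded by $C$. The shell velocities increase from left to right and are bounded above by $C$.

For $j=1,2$, consider the function equal to $\min(\hat x+j\hat u,0)|_{t=0}$ on the shells and to zero on the right of them. It extends to a nondecreasing function of $m$, bounded in terms of $\lambda$ and $V$. Averaging it over a short interval to the right of each label gives a nondecreasing function $\zeta_j$. This function vanishes on $C_k$ and beyond, its Lipschitz constant depends only on $\lambda$ and $V$, and at $t=0$
\begin{equation}\label{zeta}
\int_{\text{left of }C_k}(\hat x+j\hat u-\zeta_j)^2\,dm\le C\lambda .
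\end{equation}
The constant $C$ does not depend on $V$.

Apply Lemma \ref{vir}(ii) with $t_0=2$ and $\zeta=\zeta_2$. The dissipation between the two walls up to time $\min(T_k,\tau)$ is at most $C$. This region contains $S_{k+1}$ during the whole time required in \eqref{ass}. In the units of stage $k+1$ the bound becomes $C/\lambda\le\frac12\lambda^{-2}$.

For $S_0$ and $S_*$ we use a global estimate. Choose a smooth nondecreasing function $U_0$, equal to $\pm V$ near $\pm\infty$, with $\int\rho(u-U_0)^2dx\le C$ at $t=0$. It suffices to take $U_0=0$ on $[0,6]$, and $U_0=u_0$ on $S_*$ and on the finitely many shells where $u_0\le-1$ throughout. Let $U_t+UU_x=0$ with $U(0)=U_0$, and put
$$H=\tfrac12\rho(u-U)^2+\frac{p(\rho)-p(\sigma)-p'(\sigma)(\rho-\sigma)}{\gamma-1}.$$
Since $U_x\ge0$,
$$\frac d{dt}\int_\R H+\e\int_\R u_x(u_x-U_x)=-\int_\R U_x\big(\rho(u-U)^2+p(\rho)-p(\sigma)\big)\le2Vp(\sigma).$$
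So the total dissipation up to time $\tau$ is at most $C$. All the bounds for the shells are now improved.

For $-1\le k\le n$, let $R_k$ be the set of labels between the walls in $B_{k+1}$ and $B_k$. Here $B_{-1}$ stands for $S_*$, $B_{n+1}$ stands for $S_n$, and $\tau_{n+1}=\tau_n$. By \eqref{disj},
\begin{equation}\label{clean}
\text{Lemma \ref{stab} applies to $R_k$ up to the unscaled time }\min(t_*,\tau_{k+1}).
\end{equation}
The part of $B_k$ to the right of its wall lies in $R_{k-1}$, so its dissipation up to $T_k$ is $o(1)$. The part to the left lies in $R_k$. If stage $k$ is elastic, its dissipation up to $T_k$ is $o(1)$ as well.

Suppose in addition that $t_*=\tau$ and $k<n$. For $1.04\le t\le1.05$, the cloud of an elastic stage is then close to $\hat x=(t-1)\xi$, and both walls of $R_k$ lie outside $|\hat x|\le1/100$. The mass in this interval is therefore at most $M_*-3d_*+o(1)$.

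It remains to treat an inelastic stage $k$, and in particular the left part of $B_k$. We use the units of that stage from now on. By \eqref{clean} we may assume $T_k>\lambda\tau$, so that the elastic stage $k+1$ has completed its rebound.

\step{2} \emph{The kick drives a front through the cloud.} Use the frame $\tilde x=\hat x+1-t$, $\tilde u=\hat u-1$ of the left end of $C_k$, and label the cloud by $z=\xi+1\in(0,2)$. In the limit the undisturbed cloud is $\tilde x=(1-t)z$, $\tilde u=-z$, for $t<1$. Write $\varrho=\varrho(z-1)$ and define
\begin{gather*}
M(X)=\int_0^X\varrho\,dz,\qquad A(X)=\int_0^X(X-z)\varrho\,dz,\qquad\ell=\frac AM,\qquad\bar z=X-\ell,\\
W(X)=\frac12\int_0^X(z-\bar z(X))^2\varrho\,dz,\qquad g=\varrho\ell^3 .
\end{gather*}
Thus $\bar z(X)$ is the center of mass of $(0,X)$, and
\begin{equation}\label{alg}
A'=M,\qquad dW=\tfrac12\ell^2\,dM,\qquad d\bar z=A\,dM/M^2 .
\end{equation}
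On $(0,2)$, $M$ is comparable to $X^\alpha$ and $A$ to $X^{\alpha+1}$. There is $X_0>0$ such that on $(0,X_0]$ the function $g$ is comparable to $X^{\alpha+2}$ and satisfies $Xg'\ge g$.

Fix a small $h>0$ and put $T=1-c_1\lambda$, with $c_1$ chosen below. By Lemma \ref{vir}, Lemma \ref{front} applies to $C_k$. Let $X(t)$ and $X_+(t)$ be the $z$-coordinates of its two fronts. Let $t_1$ be the first time at which $X\ge2-3h$, or $X_+\le2-h$, or $t=\min(T,T_k)$. There is a wall $m_C$ up to time $t_1$, with coordinate $z_C\in(2-\frac52h,2-2h)$.

Lemma \ref{stab} applies between $m_C$ and the wall in $B_k$. The dissipation there is $o(1)$, so $X_+=2-o(1)$ up to $t_1$ by \eqref{sharp}. If $t_1=T_k$, the bound for $B_k$ is improved and we are done; this case cannot occur when $t_*=\tau$. Assume then that $t_1<T_k$. Pass to the limit $\kappa\to0$, keeping the notation $X$ and $t_1$. By \eqref{clean} and \eqref{sharp}, $X=0$ on $[0,\lambda\tau]$.

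Let $\varphi=\varphi_0(\xi)$ on $C_{k+1}$, with $\varphi=0$ on its left and $\varphi=1$ on its right. Put
$$Z_0(t)=\int_{m<m_C}\varphi\,\big(\tilde x-(1-t)z\,\mathbf 1_{C_k}\big)\,dm .$$
At $t=\lambda\tau$, \eqref{clean} applies to both $R_{k+1}$ and $R_k$. In the units of stage $k+1$, the velocities relative to the left end of $C_k$ are then $\xi-\frac12$ on $C_{k+1}$ and at least $-\frac13$ on $B_{k+1}$, up to $o(1)$ in $L^2$. By \eqref{beta}, we get $Z_0'(\lambda\tau)\ge c_0\lambda$ and $|Z_0(\lambda\tau)|\le C\lambda^2$. Lemma \ref{vir}(i) shows that $Z_0'$ does not decrease in the limit.

On the other hand, labels ahead of the front are undisturbed by Lemma \ref{front}(i). Since $x$ is increasing in $m$, all labels behind the front satisfy $\tilde x\le(1-t)X+o(1)$. Hence
\begin{equation}\label{kick}
c_0\lambda t-C\lambda^2\le(1-t)\big(A(X)+C\lambda X\big),\qquad\lambda\tau\le t\le t_1 .
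\end{equation}
For small $c_1$ this excludes $t_1=T$. Therefore $X(t_1)=2-3h$. Fix $t_f<t_1$ with $X(t_f)=2-4h$.

\step{3} \emph{A monotone quantity.} Use the time variable $s=t/(1-t)$. On the cloud $\bar v=(1-t)/\varrho$. The measure \eqref{sharp}, multiplied by $(1-t)^2$ and by $t^2$, becomes respectively
$$\tfrac12X_s^2\,dM(X)\qquad\text{and}\qquad\tfrac12(sX_s)^2\,dM(X).$$
In this step, integrals in $m$ start at the wall in $S_k$.

First apply Lemma \ref{vir}(ii) with $t_0=1$ and $\zeta=\zeta_1$. Initially $\hat x+\hat u=0$ on $C_k$. By \eqref{zeta}, for $t\le t_f$,
\begin{equation}\label{focus}
\int_{m<m_C}\big(\hat x+(1-t)\hat u-\zeta_1\big)^2dm\le C\lambda,\qquad\int X_s^2\,dM(X)\le C\lambda .
\end{equation}
Define $X_1$ by $M(X_1)=\lambda$. Then $X_1$ is comparable to $\lambda^{1/\alpha}$, so $X_1\gg\lambda$. Let $s_1$ be the first time at which $X=X_1$. On $[X_1/2,X_1]$ we have $\varrho\ge c\lambda/X_1$. So \eqref{focus} gives $\int X_s^3\,ds\le CX_1$ while the front crosses this interval. By H\"older's inequality, $s_1\ge cX_1$.

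Set $\Theta=\log\big(A(X)/(\lambda s)\big)$. For $X\ge X_1$ we have $\lambda X\le CA(X)$. The bound on $s_1$ and \eqref{kick} now give
\begin{equation}\label{theta}
\Theta(s_1)\le C,\qquad\Theta\ge-C\quad\text{for }s\ge s_1 .
\end{equation}

Next fix a time with $s\ge s_1$. Apply Lemma \ref{vir}(ii) on $[0,t]$, with $t_0=0$ and with $\zeta$ equal to the constant $\bar z=\bar z(X(t))$. The gas to the left of $C_k$ contributes at most $C_0\lambda X^2$ to $Q(0)$, where $C_0$ depends only on $\gamma$. Thus
\begin{equation}\label{conf}
\limsup\int_{m<m_C}\Big(\tfrac12(\tilde x-t\tilde u-\bar z)^2+t^2e\Big)dm\le E+\frac12\int_X^{z_C}(z-\bar z)^2\varrho\,dz,
\end{equation}
where
$$E=W(X)+C_0\lambda X^2-\frac12\int_0^s(sX_s)^2\,dM(X).$$
Ahead of the front, $\tilde x-t\tilde u$ converges weakly to $z$. By lower semicontinuity,
\begin{equation}\label{behind}
\limsup\frac12\int_{\text{behind the front}}(\tilde x-t\tilde u-\bar z)^2\,dm\le E .
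\end{equation}
In particular $E\ge0$.

Put $\eta=sX_s/\ell\ge0$ and $\Psi=E/g+\Theta$. Then $d\Theta=(\eta-1)\,ds/s$. Using \eqref{alg} and the identity
$$\tfrac12\eta(1-\eta^2)+\eta-1=-\tfrac12(\eta-1)^2(\eta+2),$$
we find
\begin{equation}\label{psi}
d\Psi=-\frac Eg\,d\log g-\frac12(\eta-1)^2(\eta+2)\frac{ds}s+\frac{2C_0\lambda X}g\,dX .
\end{equation}
For $X_1\le Y\le X_0$, the integral of the last term over $Y\le X\le X_0$ is at most $C\lambda Y^{-\alpha}\le C$. Also $\Psi(s_1)\le C$ and $\Psi\ge\Theta\ge-C$, by \eqref{theta}. Consequently, while $X_1\le X\le X_0$,
\begin{equation}\label{sum}
|\Theta|\le C,\qquad\int\frac Eg\,d\log g+\int(\eta-1)^2(\eta+2)\frac{ds}s\le C .
\end{equation}

\step{4} \emph{The swept gas retains almost no energy.} We claim that, for fixed $h$,
\begin{equation}\label{claim}
E(t_f)\to0\quad\text{as }\lambda\to0,
\end{equation}
uniformly in $V$ and in the limit taken in Step 2. The idea is to find one scale at which $\Psi$ and $\Theta$ nearly agree, and then to show that $\Theta$ cannot drop afterwards.

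Fix a large number $L$. Let $o_\lambda(1)$ denote quantities that tend to zero as $\lambda\to0$ with $L$ fixed. The number of disjoint intervals $[Y,LY]$ that fit in $[X_1^{2/3},X_1^{1/3}]$ tends to infinity with $1/\lambda$. For one of them, crossed by the front during $[s_a,s_b]$, both integrals in \eqref{sum} over $[s_a,s_b]$ are $o_\lambda(1)$.

Since $\Theta$ is bounded, $\log(s_b/s_a)\le C\log L$. By Cauchy--Schwarz, the oscillation of $\Theta$ on $[s_a,s_b]$ is $o_\lambda(1)$. By \eqref{psi} so is that of $\Psi$, and hence that of $E/g$. The integral of $E/g$ against $d\log g$ is $o_\lambda(1)$, while $\int d\log g\ge\log L$. With $\Theta_a=\Theta(s_a)$, we conclude that
\begin{equation}\label{good}
\Theta=\Theta_a+o_\lambda(1),\qquad E/g=o_\lambda(1)\qquad\text{on }[s_a,s_b].
\end{equation}

Let $Z(t)$ be a subsequential limit, as $\kappa\to0$, of the equi-Lipschitz functions
$$\int_{Y<z<z_C}\big(\tilde x-(1-t)z\big)\,dm .$$
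Approximating the indicator of $\{z>Y\}$ in Lemma \ref{vir}(i) shows that $Z$ is convex. It vanishes until the front reaches $Y$, so $Z/t$ is nondecreasing. As in \eqref{kick}, $Z\le(1-t)A(X)$, that is,
\begin{equation}\label{Z}
Z/t\le\lambda\exp\Theta .
\end{equation}
Before the limit, $tZ'-Z$ is the integral of $z-(\tilde x-t\tilde u)$ over $Y<z<z_C$. The labels ahead of the front contribute nothing in the limit. Moreover
$$\int_Y^X(z-\bar z(X))\varrho\,dz=M(Y)\big(\bar z(X)-\bar z(Y)\big).$$
Thus \eqref{behind} gives, a.e.\ on $[s_a,s_b]$,
$$t^2\frac d{dt}\frac Zt\ge M(Y)\big(\bar z(X)-\bar z(Y)\big)-\sqrt{2M(X)E}.$$
By \eqref{good} the square root is $o_\lambda(1)A(X)=o_\lambda(1)\lambda s$. Since $dt/t^2=ds/s^2$, integration by parts together with \eqref{good} and \eqref{alg} yields
\begin{align*}
\frac Zt\Big|_{s_b}&\ge M(Y)\int_{s_a}^{s_b}\Big(\frac1s-\frac1{s_b}\Big)d\bar z(X)-o_\lambda(1)\lambda\\
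&\ge\lambda\exp(\Theta_a)\,M(Y)\Big(\frac1{M(Y)}-\frac1{M(LY)}-\frac{\bar z(LY)}{A(LY)}\Big)-o_\lambda(1)\lambda\\
&\ge\lambda\exp(\Theta_a)\big(1-CL^{-\alpha}-o_\lambda(1)\big).
\end{align*}
By \eqref{Z} and the monotonicity of $Z/t$,
$$\Theta\ge\Theta_*:=\Theta_a-CL^{-\alpha}-o_\lambda(1)\qquad\text{for all }s\ge s_b .$$
Hence $0\le E/g\le\Psi-\Theta_*$ from time $s_b$ on. At $s_b$ we have $\Psi-\Theta_*\le CL^{-\alpha}+o_\lambda(1)$. By \eqref{psi} this bound persists while $X\le X_0$, because $\lambda Y^{-\alpha}\le C\lambda^{1/3}$. For $X_0\le X\le2-4h$, \eqref{psi} gives $d\Psi\le C_h(\Psi-\Theta_*+\lambda)\,dX$. Gronwall's inequality then shows that $E(t_f)\le C_h(L^{-\alpha}+o_\lambda(1))$. Since $L$ is arbitrary, \eqref{claim} follows. The same argument gives $\Theta(t_f)\le C_h$, so $t_f\ge\frac12$ for small $\lambda$.

\step{5} \emph{The buffer holds.} Put $\delta=E(t_f)+h+\lambda$. We have $\hat x-t\hat u=\tilde x-t\tilde u-1$ and $|\bar z(2-4h)-1|\le Ch$. By \eqref{conf}, at time $t_f$,
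\begin{equation}\label{end}
\int_{m<m_C}\big((\hat x-t\hat u)^2+e\big)\,dm\le C\delta .
\end{equation}
Now consider, between the walls in $S_k$ and $B_k$, the functional
$$Q(t)=\int\Big(\tfrac12\big(\hat x-(t+12)\hat u+12\zeta_1\big)^2+(t+12)^2e\Big)dm .$$
Observe that
$$\hat x-(t+12)\hat u+12\zeta_1=13(\hat x-t\hat u)-12\big(\hat x+(1-t)\hat u-\zeta_1\big).$$
By \eqref{focus} and \eqref{end}, the labels $m<m_C$ contribute at most $C\delta$ to $Q(t_f)$. For $m>m_C$ we use Lemma \ref{stab}. The rest of the cloud contributes at most $Ch$. The buffer contributes $o(1)$, since the limiting wave $B_k$ has $\hat x=(t+12)\hat u$, and so does the ambient gas. Thus $Q(t_f)\le C\delta$. Lemma \ref{vir}(ii), with $t_0=-12$ and $\zeta=-12\zeta_1$, gives
\begin{equation}\label{last}
\sup_{t_f\le t\le T_k}Q(t)+\int_{t_f}^{T_k}\!\!\int(t+12)^2\,d\D\le C\delta .
\end{equation}
Before $t_f$ the dissipation in the left part of $B_k$ is $o(1)$, by Step 2. By \eqref{claim} we can make $\delta$ as small as we wish, choosing first $h$ and then $\lambda$. So the first bound in \eqref{ass} holds with $\delta_0/2$.

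Finally, suppose $t_*=\tau$, so that $T_k\ge\tau$. On $C_k$ we have $\zeta_1=0$ and
$$\hat x=t\big(\hat x+(1-t)\hat u\big)+(1-t)(\hat x-t\hat u),\qquad\partial_t\frac{\hat x}{t+12}=-\frac{\hat x-(t+12)\hat u}{(t+12)^2}.$$
The first identity, with \eqref{focus}, \eqref{end} and Lemma \ref{stab} for $m>m_C$, gives $\int_{C_k}\hat x^2\,dm\le C\delta$ at time $t_f$. The second identity and \eqref{last} extend this bound to $[t_f,\tau]$. For small $\delta$, Chebyshev's inequality shows that the interval $|\hat x|\le1/100$ contains mass at least $M_*-d_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{parity}]
The finitely many quantities in \eqref{ass} vanish at $t_*=0$ and are continuous in $t_*$. By Lemma \ref{apr}, the assumptions hold up to $t_*=\tau$. The last assertion of that lemma completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix the parameters as in Theorem \ref{parity}. For $\e_0\Lambda^{n+1}<\e\le\e_0\Lambda^n$, let $(\rho_0^\e,u_0^\e)$ be the $n$-th data. Part (1) was noted in Section 2, and part (2) follows from \eqref{scale}.

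For part (3) we use the theorem of Chen--Perepelitsa \cite{CP}, in which global smooth solvability comes from Hoff \cite{Ho}. It reads as follows. Let $(\rho^\sharp,u^\sharp)$ be a pair of smooth monotone functions, constant near $\pm\infty$, with $\rho^\sharp>0$. Suppose that smooth data with $\inf\rho_0^\e>0$ satisfy $(\rho_0^\e,\rho_0^\e u_0^\e)\to(\rho_0,\rho_0u_0)$ in distributions. Suppose also that their energy relative to $(\rho^\sharp,u^\sharp)$ and the quantities
$$\int\rho_0^\e|u_0^\e-u^\sharp|\,dx,\qquad\e^2\int\frac{|\partial_x\rho_0^\e|^2}{(\rho_0^\e)^3}\,dx$$
are bounded uniformly in $\e$. Then every sequence $\e\to0$ has a subsequence along which $(\rho^\e,\rho^\e u^\e)$ converges a.e.\ to a finite-energy entropy solution of \eqref{eul} with data $(\rho_0,\rho_0u_0)$.

Only the last bound needs checking. By \eqref{scale}, that quantity is at most a fixed multiple of $\Lambda^{2n}(2^{2\alpha-1}/\lambda)^n$, which tends to zero. Apply the theorem to $\e=\e_0\Lambda^n$, once with $n$ even and once with $n$ odd. The energy bound shows that the densities converge also in $L^1_{\rm loc}$.

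For each fixed $k$, stage $k$ is elastic along one sequence and inelastic along the other. By Theorem \ref{parity}, the two limiting densities assign different masses to the same interval for a.e.\ $t\in[1.04\lambda^k,1.05\lambda^k]$. Since $k$ is arbitrary, part (3) follows. Rescaling $\rho$ and $\e$ restores the pressure $\rho^\gamma/\gamma$.
\end{proof}

\end{document}
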